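\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\sO}{\mathscr O}
\newcommand{\sfH}{\mathsf H}
\newcommand{\sfw}{\mathsf w}
\newcommand{\dbar}{\bar\partial}
\newcommand{\rel}[1]{\Omega^{#1}_{X/\Delta}(\log Y)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
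\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Limits of Hodge structures without a K\"ahler total space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the nilpotent orbit theorem, with logarithmic bounds for the Hodge metric, for every degeneration of compact K\"ahler manifolds over the unit disk. No K\"ahler condition is imposed on the total space or on the central fiber, and the variation of Hodge structure need not be polarizable. In particular, the Hodge filtration has a pure limit whenever the monodromy is finite. We also obtain a polarized limiting mixed Hodge structure when the smooth fibers are projective, and when the monodromy on $H^2$ is finite.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Limits of Hodge structures}
Let $f\colon X\to\Delta$ be a proper holomorphic map with connected fibers from a complex manifold of dimension $n+1$ onto the unit disk, smooth over $\Delta^*=\Delta\setminus\{0\}$. We call $f$ a \emph{degeneration of compact K\"ahler manifolds} if $X_t$ is K\"ahler for every $t\neq0$. The basic problem is to describe what becomes of the Hodge decomposition of $X_t$ as $t\to0$.

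Write $t=e^{2\pi iz}$ and $z=x+iy$. Over the upper half-plane, the cohomology of the fibers is a fixed graded algebra $H=\bigoplus H^k$, on which we fix a Hermitian norm $|\cdot|$. It carries the Hodge filtrations $F_z$, and $F_{z+1}=TF_z$, where $T$ is the monodromy. After a finite base change, which we always make, $T=e^N$ with $N$ nilpotent. The limit
\[
F_\infty=\lim_{y\to\infty}e^{-zN}F_z
\]
exists for reasons of coherence (\S\ref{subsec:logdr}). The content of the classical theory is that it is nondegenerate.

\begin{theorem}[Schmid~\cite{Sch73}]
Suppose that the variation is polarized by a real class in $H^2$ killed by $N$. Then $e^{zN}F_\infty$ is a Hodge structure for large $y$ and is exponentially close to $F_z$, and Hodge norms grow at most polynomially in $y$. Moreover, $F_\infty$ and the monodromy filtration $W(N)$ define a polarized mixed Hodge structure.
\end{theorem}

The polarization is equally essential in the analytic treatment of Sabbah and Schnell~\cite{SS22}. In geometry it comes from a K\"ahler form on $X$. This is the setting of Steenbrink~\cite{Ste76}, Clemens~\cite{Cle77}, and Guill\'en and Navarro Aznar~\cite{GNA90}, who work with the cohomology of the strata of the central fiber $Y$. It is also the setting of Q.~Chen~\cite{Che21}, who constructs the limit for nonreduced $Y$ by means of $\mathscr D$-modules.

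When only the fibers are K\"ahler, both approaches break down. There may be no flat polarization even locally, as in a twistor family of K3 surfaces. The strata of $Y$ may have no Hodge decomposition, since surfaces of class VII appear in degenerations of K3 surfaces and of rational surfaces~\cite{Nis88,FM83}. Nor can one argue with the family over $\Delta^*$ alone. The tori
\begin{equation}\label{eq:tori}
\C^2/\langle(1,0),\ (i,1/t),\ (0,1),\ (0,i)\rangle
\end{equation}
have trivial monodromy and a rational period map, yet $F^1_\infty H^1$ equals its own conjugate.

\subsection{Main results}
We show that the mere existence of a compact central fiber is enough for the nilpotent orbit theorem.

\begin{thmA}\label{thm:main}
Let $f$ be any degeneration of compact K\"ahler manifolds. There are constants $C$ and $y_0$ such that the following hold for $0\le x\le1$ and $y\ge y_0$.
\begin{enumerate}
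\item The filtration $e^{zN}F_\infty$ is a Hodge structure of weight $k$ on each $H^k$.
\item The Hodge projectors of $F_z$ and of $e^{zN}F_\infty$ have norm at most $y^C$, and they differ by at most $y^Ce^{-2\pi y}$.
\item For all $z$ outside a countable set, $X_t$ has a K\"ahler class whose Hodge metric $h$ satisfies $y^{-C}|v|\le|v|_h\le y^C|v|$ for all $v\in H$.
\end{enumerate}
\end{thmA}

The case $N=0$ is the unpolarized form of Griffiths' extension theorem for period maps.

\begin{corA}\label{cor:finite}
If the monodromy is finite, then after a finite base change the variation of Hodge structure extends to a variation of pure Hodge structure over $\Delta$.
\end{corA}

For example, the family~\eqref{eq:tori} cannot be completed over the origin, even after taking its product with an arbitrary family of compact K\"ahler manifolds. In two cases we recover the limiting mixed Hodge structure as well.

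\begin{thmA}\label{thm:lmhs}
Let $f$ be a degeneration of compact K\"ahler manifolds, and assume one of the following.
\begin{enumerate}
\item The smooth fibers are projective or, more generally, some fixed class in $H^2$ is K\"ahler for all $z$ in a nonempty open set.
\item The monodromy on $H^2$ is finite.
\end{enumerate}
Then $F_\infty$ and $W(N)$, centered at $k$, define a mixed Hodge structure on every $H^k$. Its primitive parts are polarized by $N$ and a real class $\alpha\in H^2$ with $N\alpha=0$. In case~$(1)$, the variation over $\Delta^*$ is itself polarized by $\alpha$.
\end{thmA}

In case (1) the class is not assumed to be invariant under the monodromy. Its invariance is part of the conclusion.

\subsection{What is new}
The earlier results known to us on non-K\"ahler total spaces restrict the central fiber or the type of the manifolds. For smooth $Y$, limits of projective and Moishezon manifolds were studied by Popovici~\cite{Pop13} and by Rao, whose work is described in~\cite{Li26,LS26}. Li~\cite{Li26} and Liu and Shen~\cite{LS26} treat smooth limits of K\"ahler manifolds with $c_1=0$, where holomorphic volume forms control the periods. K.-W.~Chen~\cite{Che24} and Sano~\cite{San24} study Hodge structures on non-K\"ahler smoothings under Hodge-theoretic assumptions on the strata.

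Theorem~\ref{thm:main} allows any K\"ahler manifolds, any singular central fiber and any monodromy. We do not prove that $(W(N),F_\infty)$ is a mixed Hodge structure outside the two cases of Theorem~\ref{thm:lmhs}. Remark~\ref{rem:open} explains where the argument stops.

\subsection{Strategy Overview}
Each component of a semistable $Y$ has a Gauduchon metric. We glue these metrics and obtain a linear functional $s_z$ on $F_z^1H^2$ with three properties (Theorem~\ref{thm:functional}). It is holomorphic in $z$, its real part $\ell_z$ is positive on the K\"ahler cone, and it is horizontal up to a relative error $O(1/y)$. This functional replaces the polarization.

Next we minimize $\ell_z$ over nef classes, normalized by a product of hard Lefschetz determinants. The minimum $M$ satisfies
\[
(\partial_x^2+\partial_y^2)M\le(-cE+C/y^2)M,
\]
where $E$ measures how far the minimizer is from being flat. Since $M>0$, the quantity $E$ is $O(1/y^2)$ on average. Thus the variation is almost polarized, and this suffices to bound the Hodge metric (Theorem~\ref{thm:energy}).

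Several ideas are borrowed. Measuring K\"ahler classes by their Gauduchon mass follows~\cite{Pop13}, and the positivity of that mass is used to exclude poles in the estimates of Rao and Li~\cite[\S3]{Li26}. Prescribing volume forms to compare with a Hermitian metric follows Chiose~\cite{Chi16}. The function $M$ is a variant of the volume of a curve class in~\cite{LX16}, and the Lie algebra identities behind it are in the spirit of~\cite{LL97}. The integration of the inequality for $M$ is the stability argument of Fischer-Colbrie and Schoen~\cite{FS80}. The use of flat polyvectors is modeled on Forni's formula~\cite{For02}.

\subsection{Outline}
Section~\ref{sec:pre} collects estimates on a semistable model. Section~\ref{sec:one} studies logarithmic one-forms on $Y$. The functional is constructed in \S\ref{sec:functional}, and the minimizing classes are studied in \S\ref{sec:energy}. The main results are proved in \S\ref{sec:proofs}.

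\section{Preliminaries}\label{sec:pre}

\subsection{Metrics on a semistable model}
Our statements are unaffected by finite base change and by modifications over $0$. By resolution of singularities and semistable reduction~\cite{KKMS73}, we may assume that $Y=\sum Y_k$ is reduced with simple normal crossings. We assume $n\ge2$, since Schmid's theorem covers curves, and we shrink $\Delta$ when necessary.

Let $Y_k^\circ$ be the complement in $Y_k$ of the other components. Let $\Sigma$ be the dual complex. It has an edge $e$ for each connected component $Y_e$ of a double intersection, and a triangle for each connected component of a triple intersection.

Throughout, $y$ is large, and estimates in the flat frame are made for $|x|\le2$. The positive constants $c,C$ are independent of $z$ and may change from line to line. A quantity is \emph{negligible} if it is $O(e^{-cy})$, and $\equiv$ denotes equality up to negligible terms.

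Fix a Hermitian form $\gamma$ on $X$ and smooth metrics on the bundles $\sO_X(Y_k)$. Let $e^{-2\pi r_k}$ be the norm of the canonical section. On $X^*=X\setminus Y$ put
\[
\chi_k=r_k/y,\qquad g=\gamma+\sum_k i\partial r_k\wedge\dbar r_k .
\]
In a chart with $t=w_0\cdots w_p$, the metric $g$ is equivalent to $\sum_{i\le p}|d\log w_i|^2+\sum_{i>p}|dw_i|^2$. Hence $X_t$ has volume $O(y^n)$, and each of its points is the center of a holomorphic ball of fixed size on which $g$ is uniformly equivalent to the Euclidean metric. Forms are measured by $g$ unless we say otherwise. We will often use the following remark.
\begin{equation}\label{eq:negl}
\parbox{0.82\textwidth}{A smooth form on $X$ with zero pullback to $\bigcap_{k\in J}Y_k$ is negligible on the set where $\chi_k\ge\delta$ for all $k\in J$, for any fixed $\delta>0$.}
\end{equation}

Fix a small $\delta>0$, to be chosen in Lemma~\ref{lem:glue}. Take a smooth nondecreasing function $\vartheta$ with $\vartheta(u)=0$ for $u\le\delta$ and $\vartheta(u)=u$ for $u\ge2\delta$. The functions
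\[
\varphi_k=\vartheta(\chi_k)\Big/\sum_l\vartheta(\chi_l)
\]
form a partition of unity, and $|d\varphi_k|=O(1/y)$. For large $y$ we have $|\varphi_k-\chi_k|\le C_0\delta$, with $C_0$ independent of $\delta$.

\begin{lem}\label{lem:flow}
Over the strip $|x|\le2$, $y\ge y_0$, the family has a smooth trivialization under which $g$ and a fixed product metric agree up to a factor $y^C$. Consequently, each form $\Phi$ on $X_t$ lies within $y^C\sup|d\Phi|$ of a closed form, whose class $[\Phi]\in H$ is linear in $\Phi$ and has norm at most $y^C\sup|\Phi|$. If $\Phi$ is a form over the strip and $d\Phi\equiv dx\wedge A+dy\wedge B$, then $d[\Phi]\equiv[A]\,dx+[B]\,dy$.
\end{lem}

\begin{proof}
In a chart where $w_0$ defines $Y_k$, the vector field $-4\pi\Re(w_0\partial/\partial w_0)$ lifts $\partial/\partial y$. The Lie derivative of $g$ along it is $O(|w_0|)$. Two such fields differ by $O(|w_0|)$, together with their first derivatives. Patch them to a lift $v_k$ near $Y_k$, and put $v=\sum\varphi_kv_k$. The Lie derivative of $g$ along $v$ is $O(1/y)$, so the flow from height $y_0$ to height $y$ distorts $g$ by at most $y^C$. This gives the trivialization.

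On the fixed fiber take the closed form $\Phi-d^*\mathbf Gd\Phi$, where $\mathbf G$ is the Green operator. Its class is the harmonic projection of $\Phi$, and $d^*\mathbf G$ is bounded in the sup norm. The last assertion follows from Cartan's formula.
\end{proof}

The \emph{mass} of a K\"ahler form $\omega$ on $X_t$ is $m(\omega)=\int_{X_t}\omega\wedge\gamma^{n-1}$. Call a family of $(2n-2)$-forms on the fibers \emph{small} if at each point it is a sum of boundedly many terms
\[
S/y,\qquad\partial\chi_k\wedge S,\qquad\dbar\chi_k\wedge S,\qquad\partial\chi_k\wedge\dbar\chi_k\wedge S,
\]
with the forms $S$ uniformly bounded with respect to $\gamma$.

\begin{lem}\label{lem:mass}
The following estimates hold uniformly for all K\"ahler forms $\omega$ on $X_t$ as $y\to\infty$.
\begin{enumerate}
\item $\int_{X_t}\omega\wedge g^{n-1}\le y^Cm(\omega)$.
\item If $\Phi$ is small, then $\int_{X_t}|\Phi\wedge\omega|=o(m(\omega))$.
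\end{enumerate}
\end{lem}

\begin{proof}
(1) In a chart, $g$ is equivalent to $i\partial\dbar\psi$ with $\psi=\sum_{i\le p}(\log|w_i|)^2+|w|^2$, and $\psi=O(y^2)$ on $X_t$. Integrate by parts $n-1$ times against cutoff functions on the chart, as in the Chern--Levine--Nirenberg inequality.

(2) By the Cauchy--Schwarz inequality it suffices to prove
\begin{equation}\label{eq:o1}
\int_{X_t}i\partial\chi_k\wedge\dbar\chi_k\wedge\omega\wedge\gamma^{n-2}=o(m(\omega)).
\end{equation}
Take a sequence of forms $\omega$ of mass one with $t\to0$, and regard them as currents of bidimension $(n-1,n-1)$ on $X$. After passing to a subsequence, $\omega\to R$ and $\chi_k^2\omega\to R'$. The current $R$ is closed, positive and supported on $Y$, and $0\le R'\le CR$.

By the Skoda--El Mir theorem and the support theorem~\cite[Ch.~III]{Dem}, the current $\mathbf 1_{Y_k^\circ}R$ is closed, and the part of $R$ on the singular locus of $Y$ is a combination of the $[Y_e]$. Since $\chi_k$ tends to $1$ near $Y_k^\circ$ and to $0$ near the other $Y_l^\circ$, we get
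\[
R'=\mathbf 1_{Y_k^\circ}R+\sum_eu_e[Y_e]
\]
with bounded functions $u_e$. On $X_t$ we have $i\partial\dbar\chi_k^2=2i\partial\chi_k\wedge\dbar\chi_k+O(1/y)\gamma$. Hence
\[
i\partial\dbar R'=\lim2i\partial\chi_k\wedge\dbar\chi_k\wedge\omega\ge0 .
\]
Thus $u_e$ is plurisubharmonic on $Y_e$ away from the triple intersections. Being bounded, it extends across them, and it is constant because $Y_e$ is compact. So $i\partial\dbar R'=0$, which proves~\eqref{eq:o1}.
\end{proof}

\subsection{Relative log de Rham complex}\label{subsec:logdr}
Let $\cA=\Omega_X^\bullet(\log Y)\otimes\cA_X^{0,\bullet}$ and $\cB=\cA/dz\wedge\cA$. These are the Dolbeault resolutions of the absolute and the relative log de Rham complex. We filter them by the holomorphic degree $F$.

Define quotient complexes $\cA_Y$ and $\cB_Y$ by replacing $\cA_X^{0,\bullet}$ with the sheaf of smooth $(0,\bullet)$-forms on the $Y_k$ that agree on the intersections. By the Mayer--Vietoris sequence, $\cB_Y$ is a fine resolution of $\rel\bullet|_Y$. A section of $\cB_Y$ gives a smooth form with logarithmic poles on each $Y_k$. Sections of $\cA$ or $\cB$ that vanish in $\cA_Y$ or $\cB_Y$ are negligible. We need two standard facts, whose proofs use the properness of $f$ and no K\"ahler condition.

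First, $R^kf_*\rel\bullet$ is locally free and is Deligne's canonical extension; see~\cite[\S2]{Ste76} or~\cite[\S3]{Che21}. So every global cocycle of $\cB_Y$ lifts to a cocycle of $\cB$, and the class of the lift on $X_t$ is $e^{zN}v(t)$ with $v$ holomorphic at $0$. The Hodge bundles are the restrictions to $\Delta^*$ of the coherent images of $R^kf_*\rel{\ge p}$. Saturating these images shows that $e^{-zN}F_z$ is holomorphic in $t$ at $0$. Its value there is $F_\infty$.

Second, $\rel n|_Y$ is the dualizing sheaf of $Y$. The trace $\sum_k\int_{Y_k}$ vanishes on $d\cB_Y$, because the residues along each $Y_e$ cancel. By Serre duality, $H^{2n-1}(Y,\cB_Y)$ is dual to $H^1(Y,\cB_Y)$, and $H^{2n-1}(Y,\cB_Y/F^n)$ is dual to
\[
\cF=\{\eta\in H^0(Y,\rel1|_Y):d\eta=0\}.
\]

\section{Logarithmic one-forms on the central fiber}\label{sec:one}

By Gauduchon's theorem~\cite{Gau77}, each $Y_k$ has a strictly positive $(n-1,n-1)$-form $G_k$ with $\partial\dbar G_k=0$. For an edge $e$ at the vertex $k$, put $a_{k,e}=\int_{Y_e}G_k>0$. Orient the edges, and define a real $1$-chain on $\Sigma$ by
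\[
j=\sum_{e\colon k\to l}(a_{l,e}-a_{k,e})\,e .
\]
The numbers $a_{k,e}$ are the jump rates of an irreducible Markov chain on the vertices. Multiplying the $G_k$ by its stationary weights, we may and do assume that $j$ is a cycle. The next theorem uses the Hodge decomposition of the nearby fibers. Write $b_1(X_t)=2q$.

\begin{thm}\label{thm:one}
\begin{enumerate}
\item The space $\cF$ has dimension $q$.
\item The cycle $j$ is a boundary in $\Sigma$.
\item There is a global section $\Theta$ of $\cB^{2n-2}$ such that $d\Theta$ has type $(n,n-1)$ and restricts to $2\partial G_k$ on each $Y_k$.
\end{enumerate}
\end{thm}

\begin{proof}
For $\eta\in\cF$, let $\eta_{k,e}\in\C$ be the residue of $\eta|_{Y_k}$ along $Y_e$. If the polar part of $\eta$ at a point is $\sum c_i\,d\log w_i$, the residues there are the differences $c_l-c_k$. They therefore form a $1$-cocycle $\operatorname{res}\eta$ on $\Sigma$. Comparison of types and Stokes' theorem give, with a universal sign,
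\begin{equation}\label{eq:res}
\int_{Y_k}\eta\wedge\partial G_k=0,\qquad
\int_{Y_k}\bar\eta\wedge\partial G_k=\int_{Y_k}\bar\eta\wedge dG_k=\pm2\pi i\sum_e\overline{\eta_{k,e}}\,a_{k,e}.
\end{equation}
Since $\partial G_k$ is closed, Stokes' theorem also gives
\begin{equation}\label{eq:exact}
\int_{Y_k}du\wedge\partial G_k=0
\end{equation}
for every function $u$ on $Y_k^\circ$ such that $du$ is bounded in logarithmic coordinates.

Compact subsets of $Y_k^\circ$ move into the nearby fibers. Let $I$ be the image of the resulting map $H^1(X_t,\R)\to\bigoplus_kH^1(Y_k^\circ,\R)$, and put $b=b_1(\Sigma)$. The functions $\varphi_k$ define a map $X_t\to\Sigma$ that sends these subsets to vertices. It is surjective on $H_1$, because the $Y_k^\circ$ are connected. Hence $\dim I\le2q-b$. Every $1$-cocycle of $\cB_Y$ lifts to $\cB$, so its periods on the $Y_k^\circ$ are limits of periods on $X_t$. Its class on $\bigsqcup Y_k^\circ$ thus lies in $I\otimes\C$. In particular we get a real linear map
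\[
\cF\to I,\qquad\eta\mapsto([\Re\eta|_{Y_k^\circ}])_k .
\]

Let $\cE$ be its kernel. The residues of $\eta\in\cE$ are real, and~\eqref{eq:res} and~\eqref{eq:exact} give
\begin{equation}\label{eq:balance}
\sum_e\eta_{k,e}\,a_{k,e}=0\quad\text{for every }k .
\end{equation}
Suppose that $\operatorname{res}\eta$ is the coboundary of a function on the vertices. By~\eqref{eq:balance} and the maximum principle, that function is constant. Then $\eta$ has no poles, and $\Re\eta$ is the differential of a pluriharmonic function on the compact manifold $Y_k$. So $\eta=0$. This shows that $\operatorname{res}\colon\cE\to H^1(\Sigma,\R)$ is injective, and
\[
2\dim_\C\cF\le\dim\cE+\dim I\le b+(2q-b)=2q .
\]

On the other hand, $f_*\rel1$ is free of rank $q$, its sections are closed, and its fiber at $0$ injects into $\cF$. So equality holds throughout. This proves (1), and shows that $\cF\to I$ and $\cE\to H^1(\Sigma,\R)$ are surjective. Summing~\eqref{eq:balance} over $k$ gives $\langle j,\operatorname{res}\eta\rangle=0$ for all $\eta\in\cE$. This proves (2).

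The forms $2\partial G_k$ have no poles, so as sections of $\rel n$ they vanish on the double intersections. They therefore define a cocycle $\Psi_Y$ of $\cB_Y$. On the $Y_k^\circ$, any $1$-cocycle of $\cB_Y$ is cohomologous to $\eta'+\bar\eta$ for some $\eta,\eta'\in\cF$. By~\eqref{eq:res} and~\eqref{eq:exact}, its pairing with $\Psi_Y$ is a multiple of $\langle j,\overline{\operatorname{res}\eta}\rangle=0$. By duality, $\Psi_Y=d\Theta_Y$ for some $\Theta_Y$, which is a cocycle of $\cB_Y/F^n$.

The sheaf $R^{2n-1}f_*\rel{\le n-1}$ is the top direct image, so it commutes with base change. Its generic rank is $q$, and its fiber at $0$ is dual to $\cF$. By (1) it is locally free. Hence $\Theta_Y$ lifts to a cocycle of $\cB/F^n$. Lifting also its component in $F^n$ gives the required $\Theta$.
\end{proof}

\section{A positive holomorphic functional}\label{sec:functional}

Let $s_z$ be a linear functional on $F_z^1H^2$ depending holomorphically on $z$. Its failure to be horizontal is the tensor
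\[
\rho(\sigma)=\partial_z\big(s(\sigma)\big)-s(\nabla_z\sigma),\qquad\sigma\in F^2_zH^2=H^0(X_t,\Omega^2),
\]
where $\nabla$ is the Gauss--Manin connection. For a K\"ahler class $\alpha$ put
\[
|\sigma|_\alpha^2=\int\sigma\wedge\bar\sigma\wedge\alpha^{n-2}\Big/\int\alpha^n .
\]

\begin{thm}\label{thm:functional}
On a half-plane $y>y_0$ there is a holomorphic functional $s$ whose real part $\ell$, restricted to real $(1,1)$-classes, satisfies $\ell_{z+1}\circ T=\ell_z$ and the following estimates. For every K\"ahler form $\omega$ on $X_t$, with class $\alpha$, and every holomorphic two-form $\sigma$,
\begin{enumerate}
\item $\ell(\alpha)\ge c\,m(\omega)$;
\item $|\rho(\sigma)|\le Cy^{-1}\ell(\alpha)\,|\sigma|_\alpha$.
\end{enumerate}
\end{thm}

\subsection{A local form at the triple intersections}
The forms $G_k$ need not have the same degree on the two sides of $Y_e$. The mismatch is $j$, and we absorb it at the triple intersections.

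For each oriented triangle $\kappa=(k_0,k_1,k_2)$ of $\Sigma$, choose a relatively compact chart around a general point of the corresponding stratum. Let its coordinates be $(w_0,w_1,w_2,w')$, with $|w_i|<3$ and $t=w_0w_1w_2$, where $w_i$ defines $Y_{k_i}$. Write $(\log w_i)/2\pi i=\zeta_i=x_i+iy_i$, so that $\sum dx_i=dx$ and $\sum y_i=y$. We choose the following data.
\begin{itemize}
\item A compactly supported form $\nu\ge0$ of top degree in $w'$, with integral $1$. If $n=2$, then $\nu=1$.
\item Forms $\xi_i=a(|w_i|)\,dx_i$, where $a=1$ on $[0,\frac12]$ and $a=0$ on $[1,\infty)$. Then $\mu_i=-d\xi_i$ is a smooth form on the $w_i$-disk with integral $1$.
\item Functions $\varrho_i\ge0$ of $|w_i|$, equal to $y_i$ for $|w_i|\le\frac14$ and to $0$ for $|w_i|\ge\frac12$. Put $\psi_i=\varrho_i/(\varrho_0+\varrho_1+\varrho_2)$.
\end{itemize}
Summing over the cyclic permutations of $(0,1,2)$, define
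\begin{align*}
Z_\kappa&=\sum_{\rm cyc}(\psi_0d\psi_1-\psi_1d\psi_0)\wedge\xi_2\wedge\nu+\sum_{\rm cyc}(\varphi_{k_1}-\psi_1)\,\mu_2\wedge\nu,\\
\tau_\kappa&=2\,d\psi_0\wedge d\psi_1\wedge\nu .
\end{align*}
For large $y$, both forms vanish near the boundary of the chart, and we extend them by zero. The form $\tau_\kappa$ is closed. Up to sign, it is dual on $X_t$ to the two-torus on which the $y_i$ and $w'$ are constant. Put $\varphi_{kl}=\varphi_kd\varphi_l-\varphi_ld\varphi_k$.

\begin{lem}\label{lem:triangle}
We have
\[
dZ_\kappa=dx\wedge\tau_\kappa+\sum_{\rm cyc}\varphi_{k_0k_1}\wedge\mu_2\wedge\nu .
\]
Moreover, $|\int_{X_t}Z_\kappa\wedge\omega|\le(C_1\delta+o(1))\,m(\omega)$ for all K\"ahler forms $\omega$, with $C_1$ independent of $\delta$.
\end{lem}

\begin{proof}
We have $d\psi_0\wedge d\psi_1=d\psi_1\wedge d\psi_2=d\psi_2\wedge d\psi_0$, and $\sum\xi_i=dx$ on the support of this form. On the support of $\mu_2$ we have $\psi_0+\psi_1=\varphi_{k_0}+\varphi_{k_1}=1$, so $\psi_0d\psi_1-\psi_1d\psi_0=d\psi_1$ and $\varphi_{k_0k_1}=d\varphi_{k_1}$. The formula for $dZ_\kappa$ follows.

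The second sum in $Z_\kappa$ satisfies the estimate, because $|\varphi_{k_1}-\psi_1|\le C_0\delta+O(1/y)$. Consider the first sum on $X_t$, where $\sum dx_i=\sum dy_i=0$. In the region where all $|w_i|\le\frac14$, it equals
\[
(d\psi_1\wedge dx_2-d\psi_2\wedge dx_1)\wedge\nu=y^{-1}\Im(d\zeta_1\wedge d\zeta_2)\wedge\nu .
\]
This has type $(n,n-2)+(n-2,n)$, so its product with $\omega$ vanishes.

Elsewhere we may assume $|w_2|\ge\frac14$. There $d\zeta_2$, $y\psi_2$ and $y\,d\psi_2$ are bounded for $\gamma$. The forms $d\psi_0$, $d\psi_1$, $\xi_0/y$ and $\xi_1/y$ are bounded combinations of $\partial\chi_{k_0}$ and $\dbar\chi_{k_0}$, up to terms that are $O(1/y)$ for $\gamma$. So the first sum is small in this region, and Lemma~\ref{lem:mass} applies.
\end{proof}

\subsection{Gluing the Gauduchon forms}
By Theorem~\ref{thm:one}, $j=\partial\sum c_\kappa\kappa$ with real coefficients $c_\kappa$. Put $\tau=\sum c_\kappa\tau_\kappa$. Let $\Psi^0$ be a smooth $(n,n-1)$-form on $X$ whose pullback to each $Y_k$ is $2\partial G_k$. It exists because these forms have zero pullback to the double intersections.

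\begin{lem}\label{lem:glue}
For sufficiently small $\delta$ and large $y$, there is a real $(2n-2)$-form $G$ on $X^*$ such that $dG\equiv\Re\Psi^0-dx\wedge\tau$ and $\int_{X_t}G\wedge\omega\ge c\,m(\omega)$ for all K\"ahler forms $\omega$ on $X_t$.
\end{lem}

\begin{proof}
Write $G_k$ as the $(n-1)$-st power of a Hermitian form and extend that form to $X$. This extends $G_k$. The form $G'=\sum\varphi_kG_k$ satisfies $\int G'\wedge\omega\ge c_0m(\omega)$, with $c_0$ independent of $\delta$. By~\eqref{eq:negl},
\[
dG'=\sum_k\varphi_kdG_k+\sum_{k<l}\varphi_{kl}\wedge(G_l-G_k)\equiv\Re\Psi^0+\sum_{k<l}\varphi_{kl}\wedge(G_l-G_k).
\]

In Lemma~\ref{lem:triangle} we may multiply $\mu_2\wedge\nu$ by $a(|w_0|)a(|w_1|)$ without changing the formula for $dZ_\kappa$. Thus
\[
\sum_\kappa c_\kappa dZ_\kappa=dx\wedge\tau+\sum_{k<l}\varphi_{kl}\wedge\nu_{kl},
\]
where the $\nu_{kl}$ are smooth forms on $X$, independent of $\delta$. The identity $j=\partial\sum c_\kappa\kappa$ says that $G_l-G_k-\nu_{kl}$ has integral zero on each component of $Y_k\cap Y_l$. Its pullback there is therefore that of $dS_{kl}$, for a smooth real $(2n-3)$-form $S_{kl}$ on $X$. Define
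\[
G=G'-\sum_\kappa c_\kappa Z_\kappa+\sum_{k<l}\varphi_{kl}\wedge S_{kl}.
\]

On the support of $d\varphi_{kl}=2\,d\varphi_k\wedge d\varphi_l$, at least three of the $\chi$'s are $\ge\delta$. Triple intersections have real dimension $2n-4$, so $d\varphi_{kl}\wedge S_{kl}$ is negligible by~\eqref{eq:negl}. So is $\varphi_{kl}\wedge(G_l-G_k-\nu_{kl}-dS_{kl})$. This gives the formula for $dG$.

The forms $\varphi_{kl}\wedge S_{kl}$ are small. Hence
\[
\int_{X_t}G\wedge\omega\ge\Big(c_0-C_1\delta\sum|c_\kappa|-o(1)\Big)m(\omega),
\]
and it remains to take $\delta$ small.
\end{proof}

\subsection{Holomorphic two-forms}

\begin{lem}\label{lem:twoforms}
Let $\alpha$ be a K\"ahler class on $X_t$, all of whose K\"ahler forms have mass at most $m$. Then every holomorphic two-form $\sigma$ satisfies
\[
\sup|\sigma|_g\le y^Cm\,|\sigma|_\alpha,\qquad\Big|\int_{X_t}\tau\wedge\sigma\Big|\le\frac Cy\,m\,|\sigma|_\alpha .
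\]
\end{lem}

\begin{proof}
Let $U\subset X_t$ be a nonempty open set, and let $\langle\cdot\rangle$ denote the average over $U$ with respect to $g$. By Yau's theorem~\cite{Yau78}, $\alpha$ contains a K\"ahler form $\omega$ such that $\omega^n/\int\alpha^n$ dominates half of the normalized volume form of $U$, provided $\partial U$ has measure zero. Then $\langle|\sigma|_\omega^2\rangle\le C|\sigma|_\alpha^2$. For any function $u\ge0$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\big\langle(|\sigma|_\omega u)^{2/3}\big\rangle^{3/2}\le C|\sigma|_\alpha\langle u\rangle .
\end{equation}

Take for $U$ a holomorphic ball of fixed size, and take $u=\tr_g\omega$. Then $|\sigma|_g\le C|\sigma|_\omega u$, and $\langle u\rangle\le y^Cm$ by Lemma~\ref{lem:mass}. The first estimate follows from~\eqref{eq:holder} and the mean value inequality.

For the second, work in the chart of a triangle $\kappa$. On the slices of $X_t$ where $w'$ is constant, write
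\[
\sigma=\sigma_{12}\,d\zeta_1\wedge d\zeta_2,\qquad\omega=i\sum_{a,b=1}^2\omega_{ab}\,d\zeta_a\wedge d\bar\zeta_b .
\]
Let $U$ be the region where all $y_i>y/4$ and $w'$ lies in a ball on which $\nu$ is bounded below. Take $u=\omega_{11}+\omega_{22}$, so that $|\sigma_{12}|\le C|\sigma|_\omega u$. Since $\sigma$ is closed, $\pm\int\tau_\kappa\wedge\sigma$ is the mean of $\sigma_{12}$ over any one of the two-tori. Apply the mean value inequality on about $y^2$ disjoint neighborhoods of tori, of fixed size. Together with~\eqref{eq:holder}, this gives
\[
\Big|\int\tau_\kappa\wedge\sigma\Big|\le C\big\langle|\sigma_{12}|^{2/3}\big\rangle^{3/2}\le C|\sigma|_\alpha\langle u\rangle .
\]

It remains to prove $\langle u\rangle\le Cm/y$. Average $\Re\omega_{ab}$ over $x_1,x_2$, and over $w'$ with weight $\nu$. Because $d\omega=0$, the result is the Hessian of a convex function of $(y_1,y_2)$. Mollify it at a small fixed scale. We obtain a convex function $\phi$ on the closed triangle $y_1,y_2\ge0$, $y_1+y_2\le y$. Subtracting an affine function, we may assume that $\phi$ and $d\phi$ vanish at the origin, so that $\phi\ge0$.

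Near the side $y_2=0$ the form $d\zeta_2$ is bounded for $\gamma$. Integrating $\omega\wedge i\,d\zeta_2\wedge d\bar\zeta_2\wedge\nu$ there gives $\int_0^y\partial_1^2\phi(y_1,0)\,dy_1\le Cm$. Hence $\phi(y,0)\le Cmy$, and in the same way $\phi(0,y)\le Cmy$. By convexity, $0\le\phi\le Cmy$ on the triangle. Now integrate by parts against a cutoff function whose second derivatives are $O(y^{-2})$. This bounds the integral of the Laplacian of $\phi$ over $\{y_0,y_1,y_2\ge y/5\}$ by $Cmy$. Since $U$ has volume at least $cy^2$, we get $\langle u\rangle\le Cm/y$.
\end{proof}

\subsection{Construction of the functional}

\begin{proof}[Proof of Theorem~\ref{thm:functional}]
Lift the section $\Theta$ of Theorem~\ref{thm:one} to $\cA$. Then
\[
d\Theta=\Psi+dz\wedge\Theta',
\]
where $\Psi$ has type $(n,n-1)$ and can be chosen equal to $\Psi^0$ in $\cA_Y$. The Gauduchon condition gives $d\Psi^0=0$ in $\cA_Y$. Hence $\Theta'$ defines a cocycle of $\cB_Y$, which lifts to a cocycle of $\cB$. By \S\ref{subsec:logdr}, the form $\Theta'|_{X_t}$ is negligibly close to a closed form, and $[\Theta']\equiv e^{zN}v$ for some $v\in H^{2n-2}$.

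By Lemma~\ref{lem:glue},
\[
d(\Re\Theta-G)\equiv\Re\big(dz\wedge(\Theta'+\tau)\big).
\]
In particular, $\Re\Theta-G$ has negligible differential along the fibers. The class $[\tau]$ is flat. Let $Q(z)$ be a polynomial with values in $H^{2n-2}$ and derivative $e^{zN}v+[\tau]$. By Lemma~\ref{lem:flow}, the function $[\Re\Theta-G]-\Re Q$ has negligible differential. We can therefore choose the constant term of $Q$ so that
\begin{equation}\label{eq:Q}
[\Re\Theta-G]\equiv\Re Q(z).
\end{equation}
The form $\Re\Theta-G$ is single-valued on $X^*$. So $\Re Q(z+1)-T\Re Q(z)$ is negligible. Being a polynomial in $x$ and $y$, it vanishes.

For a closed form $\beta$ of type $(2,0)+(1,1)$ on $X_t$, define
\[
s_z([\beta])=\int_{X_t}\Theta\wedge\beta-\int_{X_t}Q(z)\wedge[\beta].
\]
If $\beta$ is exact, it is the differential of a $(1,0)$-form, because $X_t$ is K\"ahler. Since $d\Theta|_{X_t}$ has type $(n,n-1)$, the functional is well defined. Its real part is equivariant on real $(1,1)$-classes.

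Locally, a holomorphic section of $F^pH^2$ is represented by a form $\beta\in F^p$ on the total space with $d\beta=dz\wedge\beta'$, and $\beta'$ represents its derivative. We have
\[
d(\Theta\wedge\beta)=\Psi\wedge\beta+dz\wedge(\Theta'\wedge\beta+\Theta\wedge\beta').
\]
For $p=1$ the fiber integral of the right side is a $(1,0)$-form, so $s$ is holomorphic. For $p=2$ we have $\Psi\wedge\beta=0$, and therefore
\begin{equation}\label{eq:rho}
\rho(\sigma)=\int_{X_t}\big(\Theta'-Q'(z)\big)\wedge\sigma=-\int_{X_t}\tau\wedge\sigma+O(e^{-cy})\sup|\sigma|_g .
\end{equation}

By~\eqref{eq:Q} and Lemmas~\ref{lem:flow} and~\ref{lem:mass}, we have $\ell(\alpha)=\int G\wedge\omega+O(e^{-cy})m(\omega)$. So (1) follows from Lemma~\ref{lem:glue}. We may then take $m=\ell(\alpha)/c$ in Lemma~\ref{lem:twoforms}, and (2) follows from~\eqref{eq:rho}.
\end{proof}

\section{Almost flat polarizations}\label{sec:energy}

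Decompose the Gauss--Manin connection by Hodge type:
\[
\nabla=D+\theta\,dz+\bar\theta\,d\bar z .
\]
The operators $\theta$ and $\bar\theta$ are derivations of $H$, of types $(-1,1)$ and $(1,-1)$. Parallel transport for $D$ preserves the bigrading, the real structure, the product and the integral. Flatness gives $D_{\bar z}\theta=0$ and $[D_z,D_{\bar z}]=-[\theta,\bar\theta]$.

We extend $\ell$ complex linearly to $H^{1,1}$. Let $s^{1,1}$ and $s^{2,0}$ be the components of $s$. The holomorphy of $s$ and the definition of $\rho$ give
\[
D_{\bar z}s^{1,1}=s^{2,0}\bar\theta,\qquad D_zs^{2,0}=s^{1,1}\theta+\rho .
\]
So $D_zD_{\bar z}s^{1,1}=s^{1,1}\theta\bar\theta+\rho\bar\theta$. Conjugating and using the curvature identity, we get $D_zD_{\bar z}\overline{s^{1,1}}=\overline{s^{1,1}}\theta\bar\theta+\overline{\rho\bar\theta}$. Hence, for real $(1,1)$-classes $\alpha$,
\begin{equation}\label{eq:pde}
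\big((D_x^2+D_y^2)\ell\big)(\alpha)=4\Re\ell(\theta\bar\theta\alpha)+4\Re\rho(\bar\theta\alpha).
\end{equation}

\subsection{The K\"ahler cone}
We use two theorems of Demailly and P\u aun~\cite[Theorems~4.2 and~0.9]{DP04}. A nef class $\alpha$ on a compact K\"ahler manifold is K\"ahler if $\int_Z\alpha^{\dim Z}>0$ for all irreducible analytic subsets $Z$. In a family of compact K\"ahler manifolds over a small disk, the K\"ahler cones are invariant under $D$-parallel transport outside a countable set.

Call $z$ \emph{general} if it lies outside these countable sets, for a fixed countable cover by disks, and if every rational Hodge class at $z$ remains a Hodge class on the whole half-plane. All but countably many points are general. By approximating paths, we obtain a $D$-parallel and $T$-equivariant family of closed cones $\cC_z\subset H^{1,1}_z(\R)$ that agrees with the nef cone at general points.

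Theorem~\ref{thm:functional}(1) gives $\ell(\alpha)\ge y^{-C}|\alpha|$ for K\"ahler classes. By continuity, $\ell$ is strictly positive on $\cC_z\setminus\{0\}$ for every $z$. Likewise, Theorem~\ref{thm:functional}(2) holds for all $\alpha\in\cC_z$ with $\int\alpha^n>0$.

\begin{lem}\label{lem:cone}
Let $\alpha\in\cC_z$, and let $\lambda$ be a linear functional with $\lambda\ge0$ on $\cC_z$ and $\lambda(\alpha)=0$. Then $\lambda(\Re\theta\bar\theta\alpha)\le0$.
\end{lem}

\begin{proof}
By continuity we may assume that $z$ is general. The supporting functionals at $\alpha$ form the closed convex cone generated by limits of supporting functionals at differentiable boundary points tending to $\alpha$~\cite[Theorem~25.6]{Roc70}. So we may assume that $\alpha$ is a boundary point at which $\lambda$ is unique up to scaling.

Choose an irreducible analytic subset $Z$ of dimension $p>0$ with $\int_Z\alpha^p=0$, and a K\"ahler class $\omega$. Let $k<p$ be the largest integer with $\int_Z\alpha^k\omega^{p-k}>0$. Then we may take
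\[
\lambda(b)=\int_Zb\,\alpha^k\omega^{p-k-1}.
\]
The class $[Z]\alpha^{k+1}$ contains a closed positive current of mass zero, so it vanishes. As $z$ is general, $\theta[Z]=\bar\theta[Z]=0$. Applying $\bar\theta$ and then $\theta$, we find
\[
[Z]\big(\alpha^k\,\theta\bar\theta\alpha+k\,\alpha^{k-1}\sigma\bar\sigma\big)=0,\qquad\sigma=\bar\theta\alpha .
\]
Since $\sigma$ is a holomorphic two-form, $\lambda(\theta\bar\theta\alpha)=-k\int_Z\sigma\bar\sigma\alpha^{k-1}\omega^{p-k-1}\le0$.
\end{proof}

\subsection{The Lefschetz determinant}
The usual volume $\int\alpha^n$ would control the Hodge metric only in degree two. We replace it by
\[
V(\alpha)=|P(\alpha)|^{1/d_0},\qquad P(\alpha)=\prod_{k=1}^n\det\big(\alpha^k\colon H^{n-k}\to H^{n+k}\big)^k,
\]
where $d_0=\deg P$ and the determinants are taken in flat real bases. The function $V$ is $T$-invariant. It is also $D$-parallel, because $\theta$ and $\bar\theta$ have trace zero on each $H^k$.

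If $\alpha\in\cC_z$ and $V(\alpha)>0$, then $\alpha$ satisfies hard Lefschetz, and by continuity it satisfies the Hodge--Riemann relations. So it defines a Hodge metric $h$ on $H$. We write $\|\cdot\|$ for the corresponding Hilbert--Schmidt norm, and $e_b$ for multiplication by $b\in H^2$. Evaluating on $1\in H^0$ shows that $|\sigma|_\alpha\le C\|e_\sigma\|$.

\begin{lem}\label{lem:V}
The function $V$ is concave on $\cC_z$. Let $\alpha\in\cC_z$ with $V(\alpha)=1$, and let $b$ be a real $(1,1)$-class.
\begin{enumerate}
\item If $dV_\alpha(b)=0$, then $\Hess V_\alpha(b,b)=-\|e_b\|^2/d_0$.
\item $dV_\alpha(\theta\bar\theta\alpha)=-\|e_{\bar\theta\alpha}\|^2/d_0$.
\item The derivative of $h$ in the direction $b$ has $h$-norm at most $C\|e_b\|$, and $\|\theta^*-\bar\theta\|\le C\|e_{\bar\theta\alpha}\|$. Here $C$ depends only on the Betti numbers.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(L,\sfH,\Lambda)$ be the $\mathfrak{sl}_2$-triple with $L=e_\alpha$, and let $\sfw$ be its Weil element, which is unitary for $h$. For any $b\in H^2$ put $A_b=\frac12[e_b,\Lambda]$. Since $[e_b,L]=0$, we have $[A_b,L]=e_b$. Moving $\alpha$ in the direction $b$ therefore changes $L$, $\Lambda$ and $\sfw$ to first order by $\operatorname{ad}A_b$. It follows that
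\[
d\log P(b)=\tr(A_b\sfH)=\tr(e_b\Lambda),\qquad\Hess\log P(b,b')=\tr\big(e_b[A_{b'},\Lambda]\big).
\]

By Weil's formula, the Hodge star is the product of $\sfw$, the operator $i^{p-q}$, and the sign $(-1)^{k(k+1)/2}$ in degree $k$. Moreover, $e_b$ is a highest weight vector of weight two, so $\sfw^{-1}e_b\sfw=[A_b,\Lambda]$. This gives
\[
e_b^*=-[A_{\bar b},\Lambda]\ \ (b\in H^{1,1}),\qquad e_b^*=[A_{\bar b},\Lambda]\ \ (b\in H^{2,0}),\qquad\theta^*=\sfw^{-1}\bar\theta\sfw .
\]
In particular $\|L\|^2=d_0$. For real $b\in H^{1,1}$ we get
\[
\Hess V_\alpha(b,b)=-\frac1{d_0}\Big(\|e_b\|^2-\frac{\langle e_b,L\rangle^2}{\|L\|^2}\Big).
\]
This proves the concavity and (1).

Put $\sigma=\bar\theta\alpha$. The operator $\theta-A_{\bar\sigma}$ commutes with $L$ and $\sfH$, hence with $\Lambda$ and $\sfw$. Therefore
\[
d\log P(\theta\sigma)=\tr([\theta,e_\sigma]\Lambda)=-\tr\big(e_\sigma[A_{\bar\sigma},\Lambda]\big)=-\|e_\sigma\|^2,
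\]
which is (2). Finally, $h$ depends on $\alpha$ only through $\sfw$, and $\theta^*-\bar\theta=\sfw^{-1}A_\sigma\sfw-A_\sigma$. So (3) follows from $\|A_b\|\le\sqrt{d_0}\,\|e_b\|$.
\end{proof}

\subsection{The energy estimate}
Put
\[
M(z)=\min\{\ell_z(\alpha):\alpha\in\cC_z,\ V(\alpha)=1\}.
\]
The slice $\cC_z\cap\{\ell_z=1\}$ is compact and convex, and $V$ is strictly concave on the part of it where $V>0$. So $M>0$, and the minimum is attained at a unique class $\alpha(z)$, which depends continuously on $z$. We have $M(z+1)=M(z)$ and $\alpha(z+1)=T\alpha(z)$. Let $h_z$ be the Hodge metric of $\alpha(z)$.

\begin{thm}\label{thm:energy}
The metric $h_z$ is locally Lipschitz in $z$, and for all large $u$,
\[
\int_u^{2u}\!\!\int_0^1|\nabla h|_h^2\,dx\,dy\le\frac Cu .
\]
\end{thm}

\begin{proof}
\emph{Step 1: the inequality for $M$.} By minimality,
\begin{equation}\label{eq:kkt}
\ell/M=dV_\alpha+\lambda,\qquad\lambda\ge0\text{ on }\cC,\qquad\lambda(\alpha)=0 .
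\end{equation}
Let primes denote the same objects at a nearby point, moved to $z$ by parallel transport along the segment. Since $(\lambda-\lambda')(\alpha-\alpha')\le0$, Lemma~\ref{lem:V}(1) gives
\[
\Big(\frac\ell M-\frac{\ell'}{M'}\Big)(\alpha-\alpha')\le(dV_\alpha-dV_{\alpha'})(\alpha-\alpha')=-\frac{1+o(1)}{d_0}\|e_{\alpha-\alpha'}\|^2 .
\]
As $M$ is locally Lipschitz, so is $\alpha$. The uniqueness of the minimizer gives $\partial_xM=(D_x\ell)(\alpha)$, and similarly for $y$. So $M$ is locally $C^{1,1}$, and $\ell(D_x\alpha)=0$ almost everywhere. Passing to the limit in the last inequality, we obtain almost everywhere
\[
\partial_x^2M=(D_x^2\ell)(\alpha)+(D_x\ell)(D_x\alpha)\le(D_x^2\ell)(\alpha)-\frac M{d_0}\|e_{D_x\alpha}\|^2,
\]
and similarly for $y$.

By~\eqref{eq:kkt} and Lemmas~\ref{lem:cone} and~\ref{lem:V}, we have $\Re\ell(\theta\bar\theta\alpha)\le-M\|e_{\bar\theta\alpha}\|^2/d_0$. By Theorem~\ref{thm:functional}, we have $|\rho(\bar\theta\alpha)|\le CM\|e_{\bar\theta\alpha}\|/y$. Insert these bounds in~\eqref{eq:pde}, and put
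\[
E=\|e_{D_x\alpha}\|^2+\|e_{D_y\alpha}\|^2+\|e_{\bar\theta\alpha}\|^2 .
\]
The result is
\begin{equation}\label{eq:M}
(\partial_x^2+\partial_y^2)M\le(-cE+C/y^2)\,M .
\end{equation}

\emph{Step 2: the bound for $E$.} Choose a cutoff function $\beta(y)$ supported in $[u/2,4u]$ and equal to $1$ on $[u,2u]$, with $0\le\beta\le1$ and $|\beta'|\le C/u$. All integrals below are over the cylinder $x\in\R/\Z$. Multiply~\eqref{eq:M} by $\beta^2/M$ and integrate by parts:
\begin{equation}\label{eq:E}
c\int\beta^2E\le\frac Cu+\int\big(2\beta\beta'\,\partial_y\log M-\beta^2|d\log M|^2\big)\le\frac Cu+\int\beta'^2\le\frac Cu .
\end{equation}

\emph{Step 3: the bound for $\theta$.} Let $v\ne0$ be a flat section of an exterior power of $H$, and put $B_v=h(\theta v,v)/|v|_h^2$. We have $D_zv=-\theta v$, $D_{\bar z}v=-\bar\theta v$ and $D_{\bar z}\theta=0$. By Lemma~\ref{lem:V}(3), both $Dh$ and $\bar\theta-\theta^*$ are $O(\sqrt E)$. Hence
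\[
-\partial_{\bar z}B_v=\frac{|\theta v|_h^2+|\theta^*v|_h^2}{|v|_h^2}-2|B_v|^2+O(\sqrt E\,\|\theta\|).
\]

Choose a flat complete flag in $H$ that is stable under $T$. Let $B$ be the sum of the $B_v$, with $v$ running over the determinants of its members. Then $B$ is periodic in $x$, and $|B|\le C\|\theta\|$. In an $h$-orthonormal basis adapted to the flag, the main term above for the $k$-th member is $\sum_{a\le k<b}(|\theta_{ab}|^2+|\theta_{ba}|^2)$.

A nilpotent diagonal matrix is zero. By compactness, the off-diagonal part of the nilpotent matrix $\theta$ thus has norm at least $c\|\theta\|$. Therefore
\[
-\Re\partial_{\bar z}B\ge c\|\theta\|^2-CE .
\]
Multiply by $\beta^2$ and integrate by parts. The Cauchy--Schwarz inequality and~\eqref{eq:E} give $\int\beta^2\|\theta\|^2\le C/u$. Since $|\nabla h|_h^2\le C(\|\theta\|^2+E)$, the theorem follows.
\end{proof}

\section{Nilpotent orbit theorem and limiting mixed Hodge structure}\label{sec:proofs}

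\subsection{The nilpotent orbit}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:finite}]
View $h_z$ as a positive matrix in a flat basis, and put $\Xi=\log(\tr h+\tr h^{-1})$. Then $|d\Xi|\le C|\nabla h|_h$. By Theorem~\ref{thm:energy} and the Cauchy--Schwarz inequality, $\int_0^1\Xi\,dx$ varies by at most $C$ on each interval $u\le y\le2u$. Hence
\begin{equation}\label{eq:Xi}
\int_0^1\Xi(x+iy)\,dx\le C\log y .
\end{equation}

Choose frames of the subspaces $e^{-zN}F^p_zH^k$ that are holomorphic at $t=0$, and apply $e^{zN}$ to them. Let $J(z)$ be the determinant formed by the resulting frames of $F_z^pH^k$ and $\overline{F_z^{k-p+1}H^k}$. The corresponding determinant for $e^{zN}F_\infty$ is a polynomial $J_0(y)$, because $e^{xN}$ is real and has determinant one. We have
\[
J(z)=J_0(y)+O(y^Ce^{-2\pi y}).
\]
By~\eqref{eq:Xi}, at every large height there is a point with $\Xi\le C\log y$. The two subspaces are orthogonal for $h$, so $|J|\ge y^{-C}$ at that point. Thus $J_0$ is not the zero polynomial. This proves (1).

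It follows that $|J_0|$ and $|J|$ are bounded below for all large $y$. Cramer's rule now gives (2). It also shows that the first derivatives of the Hodge projectors are $O(y^C)$, and so is the matrix of $D$ in a flat basis. For $N=0$, statement (1) says that the holomorphic extension of $F$ is pure at $t=0$. Griffiths transversality extends by continuity, and Corollary~\ref{cor:finite} follows.

For (3), let $z$ be general, and let $\square=[0,1]\times[y,y+1]$. We have $\int_\square|d\Xi|^2\le C/y$. By the Sobolev--Poincar\'e inequality, the set where $\Xi$ exceeds its mean over $\square$ by more than $1$ has area $O(y^{-K})$ for every $K$. So for any fixed $K$ and large $y$, there is a point $z'$ with $|z-z'|\le y^{-K}$ and $\Xi(z')\le C\log y$, where $C$ does not depend on $K$.

If $K$ is large, $D$-parallel transport from $z'$ to $z$ differs from the identity by at most $\frac12$. It carries $\alpha(z')$ to a nef class on $X_t$ satisfying hard Lefschetz, and it is an isometry between the two Hodge metrics. Any K\"ahler class close enough to this nef class has the required property.
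\end{proof}

\subsection{The limiting mixed Hodge structure}
We use Schmid's theorem in the following form: a polarized real nilpotent orbit $e^{zN}F$ defines a polarized mixed Hodge structure $(W(N),F)$; see~\cite[Theorem~6.16]{Sch73} and~\cite[Corollary~3.13]{CKS86}.

\begin{proof}[Proof of Theorem~\ref{thm:lmhs}]
(1) If the fibers are projective, an ample class at a general point stays of type $(1,1)$, and is therefore K\"ahler nearby. So in either case we have a flat class $\alpha$ that is K\"ahler on an open set. By analytic continuation it has type $(1,1)$ everywhere. It is then $D$-parallel, and it lies in the interior of every $\cC_z$. By equivariance, the same holds for $T^k\alpha$ for all $k\in\Z$.

Suppose that $N\alpha\neq0$, and let $p\ge1$ be maximal with $N^p\alpha\ne0$. Let $k\to\pm\infty$ in $T^k\alpha/|k|^p$. Since $\cC_z$ contains no line, $p$ is even and $N^p\alpha\in\cC_z$. In particular $\ell_z(N^p\alpha)>0$.

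By Theorem~\ref{thm:functional}, the function $u(z)=\Re s_z(\alpha)$ is positive and harmonic on a half-plane. For fixed $z$ and large $k$,
\[
u(z-k)=\ell_z(T^k\alpha)\ge ck^2 .
\]
But the Herglotz representation and dominated convergence show that a positive harmonic function on a half-plane is $o(x^2)$ along each horizontal line. This contradiction proves $N\alpha=0$. Hence $\alpha$ polarizes the variation over $\Delta^*$, and Schmid's theorem applies.

(2) Here $N=0$ on $H^2$. By Theorem~\ref{thm:main}, $F_\infty$ is a pure Hodge structure on $H^2$. Choose a general point $z_1$ of large height $y$, and a K\"ahler class $\alpha_1$ there as in Theorem~\ref{thm:main}(3). Then $|\alpha_1|\le y^C$, because $|\alpha_1|_h=\sqrt n\,|1|_h$.

Let $\alpha$ be the $(1,1)$-component of $\alpha_1$ for $F_\infty$. It is real and killed by $N$. The filtrations $e^{zN}F_\infty$ are multiplicative, so multiplication by $\alpha$ has type $(1,1)$ along the whole nilpotent orbit.

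By Theorem~\ref{thm:main}, the operators $e_\alpha$ and $e_{\alpha_1}$ differ by $O(y^Ce^{-2\pi y})$ in the Hodge norm of $\alpha_1$. The same is true of the Hodge projectors of $e^{z_1N}F_\infty$ and $F_{z_1}$. For large $y$, the class $\alpha$ therefore satisfies hard Lefschetz and the Hodge--Riemann relations for $e^{z_1N}F_\infty$. The Hodge--Riemann forms remain nondegenerate as long as $e^{zN}F_\infty$ is pure, so they remain positive on a half-plane. Each primitive part of $e^{zN}F_\infty$ is thus a polarized nilpotent orbit, and the theorem follows.
\end{proof}

\begin{ex}
Let $\phi$ be an automorphism of a compact K\"ahler manifold, and form the locally trivial family over $\Delta^*$ with monodromy $\phi$. Suppose that it extends to a proper family over $\Delta$. By Theorem~\ref{thm:lmhs}(1), a power of $\phi$ fixes a K\"ahler class. That power preserves the Hodge metric and the integral lattice, so $\phi$ has finite order on cohomology. This excludes the quasi-unipotent automorphisms of infinite order, which the monodromy theorem allows.
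\end{ex}

\begin{rem}\label{rem:open}
For an unpolarized nilpotent orbit, purity for large $y$ does not imply that $(W(N),F_\infty)$ is a mixed Hodge structure. Our estimate~\eqref{eq:E} bounds $E$ at exactly the scale $1/y^2$ of the Poincar\'e metric, so it does not force the polarization to be asymptotically flat. We do not know whether a limiting mixed Hodge structure exists for every degeneration of compact K\"ahler manifolds. By Theorem~\ref{thm:lmhs}, a counterexample would have nonprojective general fibers and infinite monodromy on $H^2$.
\end{rem}

\end{document}
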